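\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{{\mathbb R}}
\def\sA{\mathcal A}\def\sB{\mathcal B}\def\sC{\mathcal C}\def\sD{\mathcal D}
\def\sE{\mathcal E}\def\sF{\mathcal F}\def\sG{\mathcal G}\def\sK{\mathcal K}
\def\sN{\mathcal N}\def\sP{\mathcal P}\def\sR{\mathcal R}\def\sS{\mathcal S}
\def\sU{\mathcal U}
\def\fE{{\mathfrak E}}
\def\Gam{\Gamma}\def\eps{\varepsilon}\def\om{\omega}\def\vp{\varphi}
\def\osc{\mathop{\rm osc}}\def\df{\mathop{\rm def}\nolimits}
\def\proof{\medskip\noindent{\bf Proof. }}
\def\qed{\hfill$\square$\medskip}

\begin{document}

\title{\bf Uniqueness and isotropy of $p$-energies on Sierpinski carpets}
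\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $1<p<\infty$. We prove that the standard Sierpinski carpet in any dimension, the Menger sponge, and a wider class of generalized Sierpinski carpets carry a single self-similar $p$-energy, up to a constant factor. No symmetry of the energy is assumed. This energy has index one, attracts all bounded energies under renormalization, and is the scaling limit of anisotropic nonlinear resistor networks.
\end{abstract}

\section{Introduction}

Divide the unit cube of $\bR^d$ into $3^d$ equal cubes, discard the central one, and repeat in each cube that is left. The limit is the standard Sierpinski carpet in dimension $d$. Other symmetric patterns give the {\sl generalized Sierpinski carpets} (GSCs), among them the Menger sponge. Brownian motions on GSCs were built in \cite{BB1,KZ,BB4}. Barlow, Bass, Kumagai and Teplyaev \cite{BBKT} showed that these all agree: a Dirichlet form which respects the local reflections of the carpet is determined up to a constant.

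That theorem also holds for the solid cube, where its hypotheses are essential. On the cube, every norm $\|\cdot\|$ on $\bR^d$ gives a self-similar energy $\int\|\nabla u\|^p\,dx$. When $p=2$ and the energy is quadratic, symmetry selects one of these. Without symmetry, or without linearity, infinitely many remain. A carpet with holes is expected to behave differently, and to forget the microscopic law of conduction altogether. For linear media in the plane this {\sl restoration of isotropy} was conjectured by Barlow, Hattori, Hattori and Watanabe \cite{BHHW}, and was recently proved by Cao, Chen and Qiu \cite{CCQ}. See \cite{SH} for related work on linear random media.

The nonlinear theory is more recent. Self-similar $p$-energies on carpets were constructed by Shimizu \cite{Sh}, Kigami \cite{Kig}, and Murugan and Shimizu \cite{MS}, and for all GSCs and all $p$ by Murugan \cite{Mu}. Uniqueness was conjectured in \cite{MS}. The method of \cite{BBKT} subtracts one form from another, and this destroys convexity when $p\ne2$. Yang \cite{Ya} proved uniqueness among symmetric energies on the standard planar carpet, by showing that the energy has {\sl index one}: at almost every point, the gradients of any two functions are proportional. His proof uses an inequality between exponents which for $p=2$ says that the spectral dimension is less than 2. This fails for the standard carpet when $d\ge3$. For $p=2$ the index is the martingale dimension \cite{Hi1}. Hino \cite{Hi2} bounded it by the spectral dimension, and Eriksson-Bique and Murugan \cite{EM} ask whether it can exceed one on a GSC.

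In this paper we remove symmetry, linearity and the restriction on the dimension at the same time. We call a GSC {\sl monotone} if it is not the solid cube, its length scale factor is odd, and moving a retained subcube away from the center in a coordinate direction always gives a retained subcube (see Definition \ref{d:mon}). Examples are the standard carpets in all dimensions, the Menger sponge, every other non-trivial GSC with scale factor 3, and the GSCs with odd scale factor obtained by removing one central block.

Fix $1<p<\infty$, and let $\fE_p$ be the set of self-similar $p$-energies on $F$ (see Definition \ref{d:E}). Its elements need not be invariant under any isometry. Our main result is the following.

\begin{theorem}\label{t:main}
Let $F\subset\bR^d$ be a monotone GSC. Then $\fE_p$ consists of the positive multiples of a single energy $\sE$.
\end{theorem}

Let $\sC$ be the set of continuous functions of finite energy, let $\rho$ be the scale factor of $\sE$, and let $\Psi_a$ be the similitudes which define $F$. By a {\sl $p$-form} we mean the $p$-th power of a seminorm. The renormalization map is $\sR\sA(u)=\rho\sum_a\sA(u\circ\Psi_a)$.

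\begin{theorem}\label{t:attr}
Let $F$ be a monotone GSC, and let $\sA$ be any $p$-form on $\sC$ which is bounded by a multiple of $\sE$. Then there is a constant $c(\sA)\ge0$ such that $\sR^n\sA(u)\to c(\sA)\,\sE(u)$ for all $u\in\sC$.
\end{theorem}

Both theorems rest on the next one, whose terms are defined in Section \ref{s:index}.

\begin{theorem}\label{t:index}
On a monotone GSC the energy $\sE$ has index one, for every $p$.
\end{theorem}

Now fix $\lambda_1,\dots,\lambda_d>0$. Form a network whose vertices are the cells of level $n$, in which a pair of neighbors in the direction $e_i$ contributes $\lambda_i|f(T)-f(T')|^p$ to the energy. Let $C_n^i$ be the least energy of a function equal to $0$ on the cells meeting $\{x_i=0\}$ and to $1$ on those meeting $\{x_i=1\}$.

\begin{corollary}\label{c:net}
On a monotone GSC, $\rho^nC_n^i$ converges to a limit in $(0,\infty)$ which does not depend on $i$. In particular $C_n^i/C_n^j\to1$, whatever the values of $\lambda_1,\dots,\lambda_d$.
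\end{corollary}

We do not obtain these results for all non-trivial GSCs; see Remark \ref{r:open}.

Section 2 contains the definitions and the facts we take from the literature. Section 3 studies the flux of a harmonic function through a plane of symmetry. In Section 4 we prove Theorem \ref{t:index} and a zero-one law, and in Section 5 we prove the remaining results.

The proof runs as follows. The plane through the middle of a cell is a bottleneck. If a harmonic function sends no current through this plane, a folding argument shows that its energy within distance $r$ of the plane is at most about $r$. If it does send current through, the holes force that energy to be larger by a power of $r$. Suppose now that the index is at least two. A blow-up gives a linear space of harmonic functions whose energy measures are all proportional. By reflection we show that their currents through the plane are measures. So at a typical point of the plane some non-zero element of the space carries no current, while another does. Their energies then decay at different rates, which is impossible. The same comparison shows that a self-similar energy inherits the reflection symmetries of the carpet. No bound on the spectral dimension enters.

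The passage from index one to uniqueness, through a scalar density and a zero-one law, follows Yang \cite{Ya}. The blow-up to proportional energy measures is an idea of Hino \cite{Hi2}, and we carry it out with Cheeger's argument for asymptotic minimality \cite{Ch}.

We write $p'=p/(p-1)$. The letter $C$ denotes constants which may change from line to line, and which never depend on the level $n$.

\section{Preliminaries}

\subsection{Generalized Sierpinski carpets}

Let $d\ge2$, $L\ge3$ and $\sD\subset\{0,\dots,L-1\}^d$. Set $\Psi_a(x)=(x+a)/L$, and let $F$ be the non-empty compact set with $F=\bigcup_{a\in\sD}\Psi_a(F)$. Then $F$ is a GSC if the following hold (see \cite{BBKT,Mu}):
\begin{itemize}
\item $\sD$ is invariant under the isometries of the cube;
\item $\sD$ is connected for nearest neighbor adjacency;
\item any $a,b\in\sD$ with $|a-b|_\infty=1$ are joined in $\sD$ by a nearest neighbor path of length $|a-b|_1$;
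\item $(k,0,\dots,0)\in\sD$ for $0\le k<L$.
\end{itemize}
The path metric of a GSC is comparable to the Euclidean metric. We write $m_F=\#\sD$, $\mu$ for normalized Hausdorff measure, and $F^o=F\cap(0,1)^d$. Open sets are relatively open in $F$, and balls are taken in the $\ell^\infty$ norm.

\begin{definition}\label{d:mon}{\rm
A GSC is {\sl monotone} if $L=2c+1$ is odd, $m_F<L^d$, and $b\in\sD$ whenever $b\in\{0,\dots,L-1\}^d$, $a\in\sD$, and $|b_i-c|\ge|a_i-c|$ for all $i$.}
\end{definition}

From now on $F$ is monotone. Let
$$N=\#\{a\in\sD:a_1=c\}.$$
Each of these $N$ points lies in a full row of $L$ points of $\sD$ parallel to $e_1$, which we call a {\sl through row}. Some point of $\sD$ lies in no through row. Otherwise membership of $\sD$ would not depend on $a_1$, and so by symmetry would not depend on any coordinate.

Let $\sS_n$ be the set of cells of level $n$. These are the sets $T=\Psi_T(F)$, where $\Psi_T$ is a composition of $n$ of the maps $\Psi_a$. An {\sl edge} of $T$ is the image under $\Psi_T$ of an edge of the unit cube; it is contained in $T$. Let $T(r)$ be the intersection of $F$ with the open cube concentric with $T$ of side $(1+2r)L^{-n}$. For fixed $r$ these sets have finitely many {\sl shapes}, up to translation and scaling.

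A {\sl grid plane} of level $n$ is a hyperplane $\{x_i=kL^{-n}\}$. A {\sl mirror} of level $n$ in direction $i$ is a hyperplane $\Pi=\{x_i=(k+\frac12)L^{-n}\}$, $0\le k<L^n$. Since $L$ is odd, $\Pi$ is then a mirror of every higher level. We write $\Pi_n$ for the union of the cells of level $n$ which meet $\Pi$. Reflection in $\Pi$ preserves each of these cells, and there are at most $C_\Pi N^n$ of them. Let $\sigma_i$ be reflection in $\{x_i=\frac12\}$.

A function on $F$ can be copied to the cells of level $n$, composed with $\sigma_j$ on those cells whose $j$-th index is odd. The copies agree on common faces. We call this {\sl unfolding}. If $\theta=0$ on $\{x_1=0\}$ and $\theta=1$ on $\{x_1=1\}$, we can unfold $\theta$ in the directions $2,\dots,d$ along one layer of cells, and extend it by $0$ below the layer and by $1$ above.

We will also use an operation in the opposite direction. Let $T_0,\dots,T_{\ell-1}$ be consecutive cells in a row parallel to $e_1$, with $\ell$ odd. Given $u$, set
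\begin{equation}\label{e:alt}
f=\sum_{k=0}^{\ell-1}(-1)^k\,u\circ\Psi_{T_k}\circ\sigma_1^k .
\end{equation}
On the two faces the sum telescopes: $f=u\circ\Psi_{T_0}$ on $\{x_1=0\}$, and $f=u\circ\Psi_{T_{\ell-1}}$ on $\{x_1=1\}$.

\subsection{Self-similar $p$-energies}

For $T\in\sS_n$ put
$$W_T(u)=\sum_{S\in\sS_n,\ S\cap T\ne\emptyset}m_F^{2n}\int_T\int_S|u(x)-u(y)|^p\,\mu(dx)\,\mu(dy).$$

\begin{definition}\label{d:E}{\rm
$\fE_p$ is the set of pairs $(\sE,\sF)$ with the following properties.
\begin{description}
\item{(E1)} $\sE$ is a $p$-form on a subspace $\sF\subset L^p(\mu)$, and it vanishes exactly on the constants. With the norm $(\sE(u)+\|u\|_p^p)^{1/p}$, $\sF$ is a reflexive Banach space.
\item{(E2)} $\sC=\sF\cap C(F)$ is an algebra, is stable under $u\mapsto0\vee u\wedge1$, and is dense in $\sF$ and in $C(F)$.
\item{(E3)} A continuous $u$ is in $\sC$ if and only if every $u\circ\Psi_a$ is in $\sC$. For some $\rho>0$, $\sE(u)=\rho\sum_a\sE(u\circ\Psi_a)$ on $\sC$.
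\item{(E4)} (Poincar\'e inequality) There are $C,A_0$ such that, for all $n$, $T\in\sS_n$ and $u\in\sC$,
$$W_T(u)\le C\sum_{S\in\sS_n,\ S\subset T(A_0)}\sE(u\circ\Psi_S).$$
\end{description}}
\end{definition}

By \cite[Theorems 4.2 and 4.7--4.9, and (2.16)]{Mu}, $\fE_p$ contains an element with $m_F\rho\ge L^p$. By (E1), $\sF$ is separable and $\sE$ is lower semicontinuous on $L^p$, if we set $\sE=\infty$ off $\sF$.

For $f:\sS_n\to\bR$ let $V_n(f)=\sum_{S\cap T\ne\emptyset}|f(S)-f(T)|^p$. Let $\bar u_n(T)$ be the $\mu$-average of $u$ over $T$. The next lemma is a standard comparison; see \cite{MS} for the planar case.

\begin{lemma}\label{l:comp}
If $(\sE,\sF)\in\fE_p$ and $u\in C(F)$, then
\begin{equation}\label{e:comp}
C^{-1}\sup_n\rho^n\sum_{T\in\sS_n}W_T(u)\le\sE(u)\le C\liminf_n\rho^nV_n(\bar u_n).
\end{equation}
All elements of $\fE_p$ have the same $\rho$ and the same domain, and any two are comparable.
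\end{lemma}

\proof The first inequality follows from (E3) and (E4). For $T\in\sS_n$ choose $\eta_T\in\sC$ with values in $[0,1]$, equal to 1 on $T$, and with compact support in $T(1)$. We do this once for each shape, using (E2), and copy the result using (E3). Order the cells lexicographically, and set
$$\phi_T=\eta_T\prod_{S<T}(1-\eta_S),\qquad I_nf=\sum_Tf(T)\phi_T.$$
The $\phi_T$ sum to 1, and the functions $\phi_T\circ\Psi_S$ range over a finite set. Hence
\begin{equation}\label{e:In}
\sE(I_nf)\le C\rho^nV_n(f).
\end{equation}
Since $I_n\bar u_n\to u$ uniformly, the second inequality follows. Note that $V_n(\bar u_n)\le\sum_TW_T(u)$. If another element of $\fE_p$ had a factor larger than $\rho$, then (\ref{e:comp}) would give $\sE(u)=0$ for every continuous $u$ in its domain, contrary to (E2). So the factors agree, and (\ref{e:comp}) gives the rest. \qed

We now choose a convenient element of $\fE_p$, by averaging as in \cite{Kig,KS}. Let LIM be a Banach limit. Put $\sA(u)={\rm LIM}_n\,\rho^n\sum_TW_T(u)$ and $\sE={\rm LIM}_n\,\sR^n\sA$ on $\sC$, and extend $\sE$ to $\sF$ by continuity. Then $\sE\in\fE_p$ by Lemma \ref{l:comp}. This form is invariant under the isometries of the cube, and it inherits Clarkson's inequalities from $L^p$. Also $\sE(w)^{1/p}\le\sum_i\sE(u_i)^{1/p}$ whenever $|w(x)-w(y)|\le\sum_i|u_i(x)-u_i(y)|$ for all $x,y$. From now on $\sE$ denotes this element.

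\subsection{Energy measures}

The masses $\rho^n\sE(u\circ\Psi_T)$ define a measure on $\sD^{\mathbb N}$. Its image in $F$ is the energy measure $\Gam(u)$, and
\begin{equation}\label{e:ss}
\Gam(u)=\rho^n\sum_{T\in\sS_n}(\Psi_T)_*\Gam(u\circ\Psi_T).
\end{equation}
For each Borel set $B$, the map $u\mapsto\Gam(u)(B)$ is a $p$-form which satisfies Clarkson's inequalities. It is therefore uniformly convex and continuously differentiable. Set $\Gam(u;v)=\frac1p\frac d{dt}\Gam(u+tv)|_{t=0}$. We use the following calculus; see \cite{KS}.
\begin{description}
\item{(G1)} $\Gam(u;v)$ is a signed measure which is linear in $v$, with $\Gam(u;u)=\Gam(u)$ and
$|\Gam(u;v)|(B)\le\Gam(u)(B)^{1/p'}\Gam(v)(B)^{1/p}$.
\item{(G2)} $\Gam(u;u-v)-\Gam(v;u-v)\ge0$.
\item{(G3)} If $v\in\sC^k$ and $\Phi$ is $C^1$, then $\Gam(u;\Phi(v))=\sum_i\partial_i\Phi(v)\,\Gam(u;v_i)$. For $k=1$, $\Gam(\Phi(v))=|\Phi'(v)|^p\Gam(v)$.
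\item{(G4)} $\Gam(w)(\{w=0\})=0$ for $w\in\sC$. On any set of zero $\Gam(u-u')$-measure, $\Gam(u)=\Gam(u')$ and $\Gam(u;v)=\Gam(u';v)$.
\end{description}
By (G4) these measures are also defined for functions which are only locally in $\sC$. Local isometries which map cells to cells preserve them, and changes of scale multiply them by powers of $\rho$. We say that $u$ is {\sl carried by} $B$ if $\Gam(u)(B^c)=0$. A Borel set is {\sl null} if no $\Gam(u)$ charges it.

\begin{lemma}\label{l:glue}
(a) If $u,v\in\sC$ agree on the boundary of an open set $O$, then the function equal to $u$ on $O$ and to $v$ elsewhere is in $\sC$.\\
(b) Grid planes and mirrors are null.
\end{lemma}

\proof (a) We may take $v=0$. Let $\Phi_\eps$ be $C^1$ functions which vanish near $0$, satisfy $|\Phi_\eps'|\le1$, and converge uniformly to the identity. Then $1_O\Phi_\eps(u)$ is the product of $\Phi_\eps(u)$ and a cutoff function, and its energy is at most $\sE(u)$. Now use lower semicontinuity.

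(b) By (\ref{e:ss}) it is enough to treat $\{x_1=0\}$ and $\Pi=\{x_1=\frac12\}$. On $\{x_1\le L^{-n}/2\}$ replace $u$ by its reflection in $\{x_1=L^{-n}/2\}$. The new functions are in $\sC$ by (a) and (E3), and they converge uniformly to $u$. So
$$\sE(u)\le\Gam(u)(\{x_1>0\})+\lim_n\Gam(u)(\{0<x_1\le L^{-n}\}),$$
and the limit is zero.

For $\Pi$, the odd part of $u$ is handled by (G4), so let $u=u\circ\sigma_1$. By monotonicity, each cell of $\Pi_n$ has a neighboring cell on both sides in the direction $e_1$. On each half of $\Pi_n$ replace $u$ by its reflection in the adjacent grid plane, and argue as before. \qed

\subsection{Harmonic functions}

For $U$ open, let $\sC_c(U)$ be the set of functions in $\sC$ with compact support in $U$. A function $H$ which is locally in $\sC$ is {\sl harmonic} in $U$ if $\Gam(H;\vp)(U)=0$ for all $\vp\in\sC_c(U)$. By convexity, this says that no such $\vp$ lowers the energy of $H$.

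We need one regularity theorem. Volume doubling, (E4) and the capacity bound $\sE(\eta_T)\le C\rho^n$ imply the cutoff Sobolev inequality \cite{EB}. Together these imply the elliptic Harnack inequality \cite{CY}; see also \cite{Ya2}. So a bounded $H\in\sF$ which minimizes energy in $B(z,r)$ is continuous there, and for some $\alpha>0$
$$\osc_{B(z,\delta r)}H\le C\delta^\alpha\osc_{B(z,r)}H .$$
This bounds $|H(z)|$ by the mean of $|H|$ over $B(z,\delta r)$ plus $C\delta^\alpha\sup_{B(z,r)}|H|$. The usual absorption argument then bounds $H$ locally by its $L^p$ mean. Combining this with (E4), for $r$ comparable to $L^{-n}$ and $|x-z|\le r/C$ we get
\begin{equation}\label{e:hol}
|H(x)-H(z)|^p\le C(|x-z|/r)^{\alpha p}\rho^{-n}\,\Gam(H)(B(z,r)).
\end{equation}
In particular, if $T\in\sS_n$ and $H$ is harmonic in $T(1)$, then
\begin{equation}\label{e:osc}
\rho^n(\osc_TH)^p\le C\,\Gam(H)(T(1)).
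\end{equation}

Define the {\sl defect} of $u$ in $U$ by
$$\df(u,U)=\Gam(u)(U)-\inf\{\Gam(u+\vp)(U):\vp\in\sC_c(U)\}.$$

\begin{lemma}\label{l:cpt}
Let $U$ be open and not dense in $F$, and let $K\subset U$ be compact. Suppose that $\Gam(u_j)(U)$ is bounded and $\df(u_j,U)\to0$. Then there is $H\in\sC$, harmonic near $K$, such that $\Gam(u_j-H)(K)\to0$ along a subsequence.
\end{lemma}

\proof After shrinking $U$ and multiplying by a cutoff function, we may assume that $u_j\in\sC$. Let $H_j$ minimize the energy on the closure of $u_j+\sC_c(U)$ in $\sF$. By truncation $H_j$ is bounded, and by uniform convexity $\Gam(u_j-H_j)(U)\to0$. Add suitable constants on the components of $U$. Then by (\ref{e:hol}) a subsequence of $H_j$ converges locally uniformly. Let $\eta\in\sC_c(U)$, $\eta\ge0$, and put $w=H_j-H_k$. Testing both equations with $\eta w$ gives
$$\int\eta\,d[\Gam(H_j;w)-\Gam(H_k;w)]=-\int w\,d[\Gam(H_j;\eta)-\Gam(H_k;\eta)].$$
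The right side tends to $0$ as $j,k\to\infty$. By (G2) and uniform convexity, $H_j$ is Cauchy in energy on compact subsets of $U$. Its limit is harmonic, and we multiply it by a cutoff function. \qed

\section{The flux of a harmonic function}

\subsection{A resistance estimate}

Let $\sU$ be the set of $u\in\sC$ with $u=0$ on $\{x_1=0\}$ and $u=1$ on $\{x_1=1\}$, and let $\gamma=\inf_{\sU}\sE$. The next proposition says that $F$ conducts strictly better than its through rows. It is the only place where we use that $F$ has holes. The treatment of the case of equality is in the spirit of \cite{Ka}.

\begin{proposition}\label{p:strict}
We have $\gamma>0$ and $\rho N<L^{p-1}$.
\end{proposition}

\proof Unfold $u\in\sU$ along the second layer of $\sS_1$. This gives a function with energy at most $C\sE(u)$, which is $0$ on the first layer and $1$ on the third. So $\gamma>0$ by (E4).

Let $h$ minimize $\sE$ on the closure of $\sU$, with $0\le h\le1$. Minimizers are unique up to additive constants. Hence $h$ is invariant under the isometries which preserve the coordinate $x_1$, and $h+h\circ\sigma_1$ is constant. Also $h$ is continuous on $\{0<x_1<1\}$. Apply (\ref{e:alt}) to $h$ and a through row $T_0,\dots,T_{L-1}$. The resulting $f$ is in the closure of $\sU$, so
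$$\gamma\le\sE(f)\le L^{p-1}\sum_k\sE(h\circ\Psi_{T_k}).$$
Summing over the through rows gives $\rho N\le L^{p-1}$.

Suppose that equality holds. Then $h$ is constant on each cell of $\sS_1$ outside the through rows. By strict convexity, $h\circ\Psi_T-h/L$ is constant for each $T$ in a through row. Call a face {\sl lateral} if it is parallel to $e_1$, and ignore its two ends. Since $\sD$ is connected, there are two cells, one of each kind, with a common face, and this face must be lateral. So $h$ is constant on a lateral face of $F$. By symmetry it takes one value $b$ on all of them.

It follows that for each $T\in\sS_1$, $h$ takes a single value $b_T$ on the lateral faces of $T$. By continuity adjacent cells have the same value, so $b_T=b$ for all $T$. Thus $(h-b)\circ\Psi_T$ is either $0$ or $(h-b)/L$. This gives $\|h-b\|_\infty\le\|h-b\|_\infty/L$. So $h$ is constant, which contradicts $\gamma>0$. \qed

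We fix $\beta$ such that
\begin{equation}\label{e:beta}
\beta>1/L,\qquad\rho N\beta^{p-1}<1 .
\end{equation}

\subsection{Flux measures}

In this subsection and the next, $\Pi=\{x_1=t\}$ is a mirror and $\sigma$ is reflection in $\Pi$. The results hold equally in the other directions. An open set is {\sl symmetric} if it is $\sigma$-invariant and lies in $\{|x_1-t|<L^{-n}/2\}$, for some $n$ such that $\Pi$ is a mirror of level $n$.

A priori, the current which a harmonic function sends through a hyperplane is only a functional on $\sC$. The next lemma, a form of Kato's inequality, shows that on a mirror it is a measure.

\begin{lemma}\label{l:flux}
Let $H$ be harmonic in $U$. There is a signed Radon measure $\om_H$ on $\Pi\cap U$ such that
$$\int\vp\,d\om_H=\Gam(H;\vp)(\{x_1>t\}),\qquad\vp\in\sC_c(U).$$
If $U$ is symmetric, then $\om_{H\circ\sigma}=-\om_H$, and for $0\le\eta\in\sC_c(U)$,
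\begin{equation}\label{e:kato}
\int\eta\,d|\om_H|\le\Gam(H)(U)^{1/p'}\sE(\eta)^{1/p}.
\end{equation}
\end{lemma}

\proof Write $\ell(\vp)=\Gam(H;\vp)(\{x_1>t\})$. This vanishes if the support of $\vp$ misses $\Pi$. So by a partition of unity we may assume that $U$ is symmetric. Let $U_+=U\cap\{x_1>t\}$, $G=H\circ\sigma$, $w=H-G$, and $J(\vp)=\Gam(H;\vp)-\Gam(G;\vp)$. Test the equation for $H$ with the even extension of $\vp|_{U_+}$. This gives $\Gam(G;\vp)(U_+)=-\ell(\vp)$, and hence $2\ell(\vp)=J(\vp)(U_+)$.

Let $\Phi_\eps$ be $C^1$ and non-decreasing, equal to $0$ on $(-\infty,\eps]$ and to $1$ on $[2\eps,\infty)$. Since $w=0$ on $\Pi$, the function $1_{U_+}\vp\,\Phi_\eps(w)$ is in $\sC_c(U_+)$. We use it to test the equations for $H$ and $G$. For $\vp\ge0$, (G2) gives
$$\int_{U_+}\Phi_\eps(w)\,dJ(\vp)=-\int_{U_+}\vp\,\Phi_\eps'(w)\,dJ(w)\le0 .$$
Let $\eps\to0$. We see that $\ell_+(\vp)=-J(\vp)(U_+\cap\{w>0\})$ is a positive functional, and so is given by a Radon measure. The same holds for $\ell_-(\vp)=J(\vp)(U_+\cap\{w<0\})$. By (G4), $J(\vp)$ vanishes on $\{w=0\}$. Therefore $2\ell=\ell_--\ell_+$. Finally $\ell_+(\eta)+\ell_-(\eta)\le|J(\eta)|(U_+)$, and (\ref{e:kato}) follows from (G1). \qed

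For a cell $T\in\sS_n$ which meets $\Pi$, let
$$T[r]=T(r)\cap\{|x_1-t|<L^{-n}/2\}.$$
If $x\in T\cap\Pi$, then $\Pi\cap T[1]\subset B(x,2L^{-n})$. Take one cutoff function for each shape of $T[3]$ in (\ref{e:kato}). For $H$ harmonic in $T[3]$ we obtain
\begin{equation}\label{e:kato2}
|\om_H|(B(x,2L^{-n}))\le C\rho^{n/p}\,\Gam(H)(T[3])^{1/p'}.
\end{equation}

\subsection{Decay of energy near a mirror}

\begin{lemma}\label{l:decay}
Let $b>1/L$. There is a constant $C_b$, and for each $m\ge2$ there is $\eps_m>0$, such that the following holds. Let $T\in\sS_n$ meet $\Pi$, where $\Pi$ is a mirror of level $n\ge1$. Let $G$ be harmonic in $T[3]$, with
$$|\om_G|(T[1])\le\eps_m\,\rho^{n/p}\,\Gam(G)(T[3])^{1/p'}.$$
Then, summing over the cells $T'\in\sS_{n+m}$ which lie in $T$ and meet $\Pi$,
$$\sum_{T'}\Gam(G)(T'[3])\le C_b\,b^m\,\Gam(G)(T[3]).$$
\end{lemma}

\proof We rescale so that $T$ has level $0$, and normalize so that $\Gam(G)(T[3])=1$. Put
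$$r_m=\tfrac12+\tfrac1{2m},\qquad a_m=\Gam(G)(T[r_m]\cap\Pi_m).$$
The sets $T'[3]$ have bounded overlap, so the sum is at most $Ca_m$. There are finitely many shapes. Hence, by Lemma \ref{l:cpt} applied to $K=\overline{T[1]}\cap\Pi_1$, it is enough to show that $a_m\le Cb^m$ for all $m$ when $G$ is harmonic near $K$, $\Gam(G)(K)\le1$, and $\om_G=0$ on $T[1]$.

Let $m$ be large. Divide the upper half of $\Pi_m$ into $L$ slabs $P_1,\dots,P_L$ of thickness $L^{-m-1}/2$, numbered away from $\Pi$. Thus $P_1$ is the upper half of $\Pi_{m+1}$. The plane between $P_k$ and $P_{k+1}$ is a grid plane or a mirror of level $m+1$. Since $F$ is monotone, reflection in this plane maps $P_k$ into $P_{k+1}$. Composing these reflections gives a map $\pi_k$ which folds $P_1\cup\dots\cup P_k$ into $P_k$. We let $\pi_k$ be the identity above $P_k$. It maps each point to a point of the same cell of level $m$.

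Let $r$ be a multiple of $L^{-m}$ with $r_{m+1}\le r\le r_m-2L^{-m}$. Let $\eta=1-\prod(1-\eta_S)$, where $S$ runs over the cells of $\Pi_m$ in the closure of $T[r]$. Let $Z$ be the collection of the other cells of $\Pi_m$ which touch these. The function $\vp=\eta\,(G\circ\pi_k-G)$, extended evenly across $\Pi$, is a test function. Since $\om_G=0$, convexity shows that adding $\vp$ to $G$ does not lower its energy in $\{x_1>t\}$.

Write $E_k=\Gam(G)(P_k\cap T[r])$ and $s_k=E_1+\dots+E_k$. On $P_j\cap T[r]$, $j\le k$, we have $G+\vp=G\circ\pi_k$, which has energy at most $E_k$ there. On a cell $S\in Z$, the energy of $G+\vp$ is at most
$$C\,\Gam(G)(S)+C\rho^m(\osc_SG)^p\le C\,\Gam(G)(S(1)),$$
by (\ref{e:osc}). Hence
$$s_k\le kE_k+\delta,\qquad\hbox{where }\ \delta=C\sum_{S\in Z}\Gam(G)(S(1)).$$
For $k\ge2$ this can be written as
$$\frac{s_{k-1}}{k-1}\le\frac{s_k}k+\frac\delta{k(k-1)},$$
so that $E_1\le s_L/L+\delta$. The same holds below $\Pi$.

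There are at least $C^{-1}L^m/m^2$ choices of $r$. The sets $S(1)$ which occur have bounded overlap, and lie in $T[r_m]\cap\Pi_{m-1}$. Choosing the best $r$, we get
$$a_{m+1}\le L^{-1}a_m+Cm^2L^{-m}a_{m-1}.$$
Since $b>1/L$ and $a_m\le1$, it follows that $a_m\le Cb^m$. \qed

The next proposition is the heart of the paper.

\begin{proposition}\label{p:key}
Let $H$ be harmonic in $U$, and let $\nu$ be a finite measure on $U$ with $\Gam(H)\le\nu$. Suppose that for $|\om_H|$-a.e.\ $x$ there are a function $G$, harmonic in $U$, and an integer $j$, such that $j^{-1}\nu\le\Gam(G)\le j\nu$ and
\begin{equation}\label{e:small}
|\om_G|(B(x,r))=o\bigl(|\om_H|(B(x,r))\bigr)\quad\hbox{as }r\to0 .
\end{equation}
Then $\om_H=0$.
\end{proposition}

\proof Fix $j$. Choose $b\in(1/L,\beta)$, and then $m\ge2$ with $j^2C_bb^m\le\beta^m$. Let $\eps>0$ be small, and let $n_0$ be large. Let $E$ be the set of $x\in\Pi$ with $B(x,5L^{-n_0})\subset U$ for which there is a $G$ as above, with this $j$, satisfying
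$$|\om_G|(B(x,2L^{-n}))\le\eps\,|\om_H|(B(x,2L^{-n})),\qquad n\ge n_0 .$$
As $j$ and $n_0$ vary, these sets cover $|\om_H|$-almost all of $\Pi\cap U$. So it is enough to show that $E$ has outer $|\om_H|$-measure zero.

Let $T\in\sS_n$, $n\ge n_0$, contain a point $x\in E$. By (\ref{e:kato2}) and $\Gam(H)\le j\Gam(G)$, the function $G$ attached to $x$ satisfies the hypothesis of Lemma \ref{l:decay}, if $\eps$ is small in terms of $j$ and $m$. Hence
$$\sum_{T'}\nu(T'[3])\le\beta^m\nu(T[3]).$$
This inequality no longer involves $G$, and so it can be iterated. For $n=n_0+km$ we get $\sum_T\nu(T[3])\le C\beta^n$, where the sum is over the $T\in\sS_n$ which meet $E$. There are at most $CN^n$ such cells. By (\ref{e:kato2}) and H\"older's inequality,
$$\sum_T|\om_H|(T)\le C\rho^{n/p}\sum_T\nu(T[3])^{1/p'}\le C(\rho N\beta^{p-1})^{n/p}.$$
This tends to $0$ by (\ref{e:beta}). \qed

\begin{lemma}\label{l:cut}
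Let $H$ be harmonic in $F^o$, with $\om_H=0$ on $\Pi$. Then there are $\chi_m\in\sC$, with values in $[0,1]$, equal to $0$ below $\Pi_m$ and to $1$ above it, such that $|\Gam(H;\chi_m)|(K)\to0$ for every compact $K\subset F^o$.
\end{lemma}

\proof Unfold a fixed $[0,1]$-valued element of $\sU$ along $\Pi_m$. Then $\sE(\chi_m)\le C(\rho N)^m$. By Lemma \ref{l:decay}, $\Gam(H)(K\cap\Pi_m)\le C\beta^m$. Now use (G1) and (\ref{e:beta}). \qed

Let $D$ be a region cut out by finitely many mirrors on which $\om_H=0$. Taking products of the functions $\chi_m$ and $1-\chi_m$, we obtain functions $\chi_{D,m}\in\sC$ which converge to $1_D$ off these mirrors, and which satisfy
\begin{equation}\label{e:cut}
|\Gam(H;\chi_{D,m})|(K)\to0\quad\hbox{for all compact }K\subset F^o .
\end{equation}
If the regions $D$ are all those cut out by a given family of mirrors, then the $\chi_{D,m}$ sum to 1 for large $m$.

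\subsection{Directions of flux}

For $H\in\sC$ harmonic in $F^o$, let $I(H)$ be the set of $i$ such that $\om_H\ne0$ on some mirror in direction $i$.

\begin{lemma}\label{l:dir}
Let $H\in\sC$ be harmonic in $F^o$ and non-constant. Then:\\
(a) for some $i\in I(H)$, $H$ is non-constant on some edge parallel to $e_i$;\\
(b) $I(H)$ has at least two elements.
\end{lemma}

\proof Write $I=I(H)$. The mirrors of level $n$ in the directions outside $I$ cut $F$ into closed regions $D$, to which (\ref{e:cut}) applies.

(a) Suppose that the statement fails. Call a face of a cell an $I$-face if it is spanned by the directions in $I$; when $I=\emptyset$ this means a vertex. By monotonicity and the last condition on $\sD$, the edges of any given level which lie in an $I$-face form a connected set. These sets become dense in the face, so $H$ is constant on every $I$-face.

Each $D$ is centered on a plane spanned by the directions in $I$. Every cell of level $n$ which meets $D$ has an $I$-face in this plane, and if two such cells touch then so do these faces. Hence there is $c_D\in\sC$, locally constant near $D$, with $|H-c_D|\le\delta_n$ near $D$. Here $\delta_n=\max_{T\in\sS_n}\osc_TH$. Let $0\le\eta\in\sC_c(F^o)$. Test the equation with $\eta\,\chi_{D,m}(H-c_D)$, and let $m\to\infty$. This gives
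$$\int_D\eta\,d\Gam(H)\le\delta_n|\Gam(H;\eta)|(D).$$
Sum over $D$ and let $n\to\infty$. We obtain $\sE(H)=0$, a contradiction.

(b) By (a), $I\ne\emptyset$. Suppose that $I=\{1\}$, so that the regions $D$ are columns. Let $\Pi=\{x_1=t\}$ be a mirror, and let $\vp\in\sC_c(F^o)$. At most $CN^n$ columns meet $\Pi$. For each of these let $\vp_D$ be a value of $\vp$ on $D\cap\Pi$, and put $f=\sum\vp_D\chi_{D,m}$. For $n$ large, and then $m$ large, $f$ is uniformly close to $\vp$ on $\Pi\cap F$.

Fix a small $\delta>0$. By unfolding a multiple of an element of $\sU$ along each layer of level $n$, we can construct $\psi\in\sC$ with $0\le\psi\le1$, $\psi=1$ on $\Pi$, $\psi=0$ for $|x_1-t|\ge\delta$, and $\Gam(\psi)(T)\le C\rho^nL^{-np}$ for all $T\in\sS_n$. Then
$$\int f\,d\om_H=\int_{\{x_1>t\}}\psi\,d\Gam(H;f)+\int_{\{x_1>t\}}f\,d\Gam(H;\psi).$$
The first term tends to $0$ as $m\to\infty$. The support of $f$ meets at most $CN^nL^n$ cells of level $n$, so the second term is at most $C(\rho NL^{1-p})^{n/p}$ in absolute value. By Proposition \ref{p:strict}, $\int\vp\,d\om_H=0$. Since $\Pi$ and $\vp$ were arbitrary, $1\notin I$, a contradiction. \qed

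\section{The index and tail sets}\label{s:index}

\subsection{Blow-ups}

Let $u=(u_1,\dots,u_k)\in\sC^k$, and put $\nu_u=\sum_i\Gam(u_i)$. For rational $\xi\in\bR^k$ let
$$Q_x(\xi)=\frac{d\Gam(\xi\cdot u)}{d\nu_u}(x).$$
For $\nu_u$-a.e.\ $x$ this extends to a $p$-form on $\bR^k$. The {\sl index} of $\sE$ is the supremum of those $k$ such that, for some $u\in\sC^k$, $Q_x^{1/p}$ is a norm on a set of positive $\nu_u$-measure.

For $T\in\sS_n$ with $\nu_u(T)>0$, set
$$u^T=(\rho^n/\nu_u(T))^{1/p}\,u\circ\Psi_T .$$
Convergence and compactness in $\sC$ will refer to the seminorm $\sE^{1/p}$. Such convergence implies convergence of the energy measures in total variation.

\begin{proposition}\label{p:blow}
Let $u\in\sC^k$ and $\Lambda>1$. There are families $\sG_n\subset\sS_n$ with
$$\liminf_n\sum_{T\in\sG_n}\nu_u(T)\ge(1-3^d/\Lambda)\,\nu_u(F),$$
which have the following property. If $T_j\in\sG_{n_j}$ and $n_j\to\infty$, then along a subsequence $u^{T_j}$ converges to some $h\in\sC^k$, and:\\
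(a) $\nu_h(F)=1$, and every $\xi\cdot h$ is harmonic in $F^o$;\\
(b) $\Gam(\xi\cdot h)=Q(\xi)\,\nu_h$, where $Q$ is the limit of the $\nu_u$-averages of $Q_x$ over $T_j$;\\
(c) the functions $\xi\cdot h$ of energy one lie in a compact set which depends only on $\Lambda$.
\end{proposition}

\proof We first show that, for $v\in\sC$,
\begin{equation}\label{e:def}
\sum_{T\in\sS_n}\df(v,T(1))\to0 .
\end{equation}
Split $\sS_n$ into $3^d$ families, in each of which the sets $T(1)$ are disjoint. For one family, replace $v$ on each $T(1)$ by a near minimizer, truncated to the range of $v$ on $T(1)$. The new functions converge uniformly to $v$ as $n\to\infty$. By lower semicontinuity the energy saved tends to $0$, which proves (\ref{e:def}).

Next, approximating $Q_x(\xi)$ in $L^1(\nu_u)$ by continuous functions gives
\begin{equation}\label{e:vmo}
\sum_{T\in\sS_n}\inf_{s\in\bR}\int_{T(1)}|Q_x(\xi)-s|\,\nu_u(dx)\to0 .
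\end{equation}
Discard the cells with $\nu_u(T(1))\ge\Lambda\nu_u(T)$. Their total mass is at most $3^d\nu_u(F)/\Lambda$. Then discard further cells, of total mass $o(1)$, so that for each rational $\xi$ the terms of (\ref{e:vmo}), and of (\ref{e:def}) with $v=\xi\cdot u$, are $o(\nu_u(T))$ uniformly over the cells which remain. These form $\sG_n$.

Given $T_j$, we may assume that all the sets $T_j(1)$ have the same shape. Lemma \ref{l:cpt}, with $U=T(1)$ and $K=T$, gives the limit $h$ and (a). Property (b) follows from (\ref{e:vmo}). In both cases we argue for rational $\xi$ and extend by continuity.

If $\xi$ is rational and $Q(\xi)>0$, then $v=\xi\cdot u$ satisfies $\Gam(v)(T_j(1))\le2\Lambda\,\Gam(v)(T_j)$ for large $j$, and $\df(v,T_j(1))=o(\Gam(v)(T_j))$. By Lemma \ref{l:cpt} and a diagonal argument, the normalized limits of all sequences with these two properties form a compact set. This proves (c). \qed

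\subsection{The index is one}

{\bf Proof of Theorem \ref{t:index}.} Suppose that $u\in\sC^k$, and that for some $\delta>0$ the set
$$B=\{x:Q_x(\xi)\ge\delta|\xi|^p\hbox{ for all }\xi\}$$
has positive $\nu_u$-measure. By martingale convergence we may replace $u$ by some $u\circ\Psi_S$, and assume that $\nu_u(B)>\frac34\nu_u(F)$. Take $\Lambda=2\cdot3^d$. For each large $n$ there is then $T\in\sG_n$ with $\nu_u(B\cap T)\ge\frac18\nu_u(T)$. So Proposition \ref{p:blow} gives a limit $h$ for which $Q^{1/p}$ is a norm.

The unit sphere of a $k$-dimensional normed space contains $k$ points at mutual distance at least 1. So by (c), $k$ is bounded, and the index is finite. We now take $k$ equal to the index, and suppose that $k\ge2$.

Let $\vp\in\sC$. The $p$-form on $\bR^{k+1}$ attached to $(h,\vp)$ is degenerate almost everywhere. At $\nu_h$-a.e.\ $x$ its restriction to $\bR^k$ is a positive multiple of $Q$, so its kernel contains a vector $(a_\vp(x),-1)$. Thus the part of $\Gam(\xi\cdot h+s\vp)$ which is absolutely continuous with respect to $\nu_h$ has density $Q(\xi+sa_\vp)$. The singular part is of order $|s|^p$. The function $Q(\xi)=\sE(\xi\cdot h)$ is differentiable, and we obtain
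\begin{equation}\label{e:lin}
\Gam(\xi\cdot h;\vp)=p^{-1}\,\nabla Q(\xi)\cdot a_\vp\ \nu_h .
\end{equation}
Since $Q$ is convex and grows faster than linearly, $\nabla Q$ maps $\bR^k$ onto $\bR^k$. For $\zeta\ne0$ let $h_\zeta=\xi\cdot h$, where $\nabla Q(\xi)=p\zeta$. Then $h_\zeta$ is harmonic in $F^o$, and $\Gam(h_\zeta)$ is a positive multiple of $\nu_h$. By (\ref{e:lin}), on any mirror the flux measure of $h_\zeta$ is a linear function of $\zeta$.

Let $H=h_{e_1}$. By Lemma \ref{l:dir} there is a mirror on which $\om_H\ne0$. Let $\om'$ be the flux measure of $h_{e_2}$ on this mirror. By the differentiation theorem for Radon measures on $\bR^d$, for $|\om_H|$-a.e.\ $x$ there is $s\in\bR$ such that
$$|\om'-s\,\om_H|(B(x,r))=o\bigl(|\om_H|(B(x,r))\bigr).$$
So $G=h_{e_2-se_1}$ satisfies (\ref{e:small}). Proposition \ref{p:key}, with $\nu=\Gam(H)$, now gives $\om_H=0$. This is a contradiction. \qed

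\subsection{A zero-one law}

In this subsection all relations between sets are understood up to null sets. By unfolding, every element of $\sC$ has the form $u\circ\Psi_T$ for a given $T$. So by (\ref{e:ss}), the class of null sets is preserved by the maps $\Psi_T$ and their inverses.

We call $A$ a {\sl tail set} if for each $n$ the set $A_n=\Psi_T^{-1}(A)$ is the same for all $T\in\sS_n$. Each $A_n$ is then a tail set. So is $gA$ for every isometry $g$ of the cube, and $(gA)_n=gA_n$.

\begin{theorem}\label{t:01}
Every tail set is null or has null complement.
\end{theorem}

\proof Suppose that $Z$ is a counterexample. We break the argument into steps.

\smallskip\noindent Step 1. We construct a finite family $\sP$ of at least two disjoint tail sets, permuted by the isometries of the cube, each of which carries a non-constant function in $\sC$ that is harmonic in $F^o$.

Consider the non-null atoms $A$ of the algebra generated by the sets $gZ$. For each atom choose $u\in\sC$ with $\Gam(u)(A)>0$, and apply Proposition \ref{p:blow} with $k=1$ and $\Lambda$ large. By martingale convergence, for all large $n$ we can choose $T_n\in\sG_n$ so that $\Gam(u^{T_n})(A_n^c)\to0$. Pass to a sequence $n_j$, the same for all atoms, along which these functions converge to limits $h_A$, and $\sum_j\Gam(h_A)(A_{n_j}^c)<\infty$. By the Borel--Cantelli lemma, $h_A$ is carried by $\liminf_jA_{n_j}$. These sets form $\sP$.

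For $A\in\sP$ let $I(A)$ be the union of the sets $I(H)$, over all $H\in\sC$ which are harmonic in $F^o$ and carried by $A$. By Lemma \ref{l:dir}, $I(A)$ has at least two elements.

\smallskip\noindent Step 2. We show that $\sigma_iA=A$ whenever $i\in I(A)$.

If not, then $A$ and $\sigma_iA$ are disjoint. Take $H$ carried by $A$, and a mirror $\Pi$ of level $n$ in direction $i$ on which $\om_H\ne0$. On each cell $T$ of $\Pi_n$, the reflection $\sigma$ in $\Pi$ equals $\Psi_T\circ\sigma_i\circ\Psi_T^{-1}$. So on a symmetric neighborhood of $\Pi\cap F^o$, the function $H\circ\sigma$ is carried by $\sigma_iA$. Put $G=H+H\circ\sigma$. By (G4),
$$\Gam(G)=\Gam(H)+\Gam(H\circ\sigma),\qquad\Gam(G;\vp)=\Gam(H;\vp)+\Gam(H\circ\sigma;\vp).$$
Thus $G$ is harmonic, and $\om_G=0$ by Lemma \ref{l:flux}. Proposition \ref{p:key}, with $\nu=\Gam(G)$, gives $\om_H=0$, a contradiction.

\smallskip\noindent Step 3. Let $A\ne A'$ be in $\sP$, with $\sigma_jA=A$ for all $j\in I(A')$. Suppose that some $u\in\sC$ carried by $A$ is non-constant on an edge parallel to $e_i$. We show that $i\notin I(A')$.

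Take $i=1$, and suppose that $1\in I(A')$. Passing to a shorter edge, we may assume that $u$ takes different values at its two ends. Apply (\ref{e:alt}) to the row of cells of level $n$ along this edge. Since $\sigma_1A=A$, the result $f$ is carried by $A_n$. For large $n$, the ranges of $f$ on $\{x_1=0\}$ and $\{x_1=1\}$ lie in disjoint closed intervals. Composing with a $C^1$ function, we get $\theta\in\sU$ with $0\le\theta\le1$, carried by $A_n$.

Let $H'\in\sC$ be harmonic in $F^o$ and carried by $A'$. Let $\Pi=\{x_1=t\}$ be a mirror, and let $\vp\in\sC_c(F^o)$ have support $K$. Unfold $1-\theta$ along the layer of level $n$ just above $\Pi_n$. This gives $\psi_1\in\sC$, equal to $1$ below the layer and to $0$ above it. Define $\psi_0$ in the same way, but using only the reflections $\sigma_j$ with $j\in I(A')$. Let $Y$ be the union of the grid planes of level $n$ in the directions outside $I(A')$. Off $Y$, the function $\psi_0$ is locally in $\sC$ and is carried by $A$, so $\Gam(H';\psi_0)=0$ there.

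The function $H'$ has no flux in the directions outside $I(A')$. So by (\ref{e:cut}), for any $\delta>0$ there is $\chi\in\sC$ with values in $[0,1]$, which vanishes near $Y$, equals $1$ outside the $\delta$-neighborhood of $Y$, and satisfies $|\Gam(H';\chi)|(K)<\delta$. Put $\psi=\chi\psi_0+(1-\chi)\psi_1$. Then $\psi\in\sC$, and
$$\Gam(H';\psi)=(1-\chi)\,\Gam(H';\psi_1)+(\psi_0-\psi_1)\,\Gam(H';\chi).$$
Since $Y$ is null, $|\Gam(H';\psi)|(K)\to0$ as $\delta\to0$. Now $\psi=1$ on $\Pi$, so we may use the test function $\vp\psi$ to compute $\int\vp\,d\om_{H'}$. Letting $\delta\to0$,
$$\Bigl|\int\vp\,d\om_{H'}\Bigr|\le|\Gam(H';\vp)|(\{t<x_1<t+2L^{-n}\}).$$
Letting $n\to\infty$ gives $\om_{H'}=0$. As $H'$ and $\Pi$ were arbitrary, $1\notin I(A')$, a contradiction.

\smallskip\noindent Step 4. Let $A\in\sP$. By Lemma \ref{l:dir} there are distinct $i,i'\in I(A)$, and a function carried by $A$ which is non-constant on an edge parallel to $e_i$.

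Suppose that $A'=\sigma_jA\ne A$ for some $j$. Then $I(A')=I(A)$, so Steps 2 and 3 give $i\notin I(A)$, which is false. Hence every $\sigma_j$ fixes $A$, and Step 3 applies to every $A'\ne A$.

Let $g$ be a permutation of the coordinates which sends $i$ or $i'$ to $i$. Then $i\in I(gA)$, so $gA=A$ by Step 3. Such permutations generate the symmetric group. Therefore, for every $j$, the set $A$ carries a function which is non-constant on an edge parallel to $e_j$. By Step 3, $I(A')=\emptyset$ for all $A'\ne A$. This contradicts Step 1. \qed

\section{Uniqueness}

\begin{proposition}\label{p:uni}
Let $\sA_0,\sA_1,\dots$ be $p$-forms on $\sC$ with $\sA_k\le C\sE$ and $\sA_k=\sR\sA_{k+1}$ for all $k$. Then $\sA_0$ is a constant multiple of $\sE$.
\end{proposition}

\proof The masses $\rho^n\sA_{k+n}(u\circ\Psi_T)$, $T\in\sS_n$, are consistent, and so define measures $\Gam_k(u)\le C\Gam(u)$. For each Borel set $B$, the map $u\mapsto\Gam_k(u)(B)$ is a $p$-form.

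Let $u\in\sC^2$. The densities of $\Gam_k(\xi\cdot u)$ with respect to $\nu_u$ give $p$-forms $Q'_x\le CQ_x$ on $\bR^2$. By Theorem \ref{t:index}, $Q_x$ has a non-trivial kernel, so $Q'_x$ is a multiple of $Q_x$. Apply this to all pairs from a countable dense subset of $\sC$. We obtain a bounded Borel function $\kappa_k$ such that
$$\Gam_k(u)=\kappa_k\,\Gam(u)\quad\hbox{for all }u\in\sC .$$
By construction $\Gam_0(u)=\rho^n\sum_T(\Psi_T)_*\Gam_n(u\circ\Psi_T)$. Comparing this with (\ref{e:ss}), we see that $\kappa_0\circ\Psi_T=\kappa_n$ off a null set, for every $T\in\sS_n$. So the sets $\{\kappa_0>s\}$ are tail sets, and $\kappa_0$ is constant by Theorem \ref{t:01}. \qed

\noindent{\bf Proof of Theorem \ref{t:main}.} Let $\sE'\in\fE_p$. By Lemma \ref{l:comp} it has domain $\sF$, is comparable to $\sE$, and satisfies $\sR\sE'=\sE'$. Apply Proposition \ref{p:uni} with $\sA_k=\sE'$, and use the density of $\sC$. \qed

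\noindent{\bf Proof of Theorem \ref{t:attr}.} The forms $\sR^n\sA$ are all bounded by $C\sE$, and so are equicontinuous on bounded sets. Choose $n_j\to\infty$ such that $\sR^{n_j-k}\sA$ converges pointwise on $\sC$ for every $k\ge0$. By Proposition \ref{p:uni}, $\sR^{n_j}\sA\to c\,\sE$ for some $c$, and the convergence is uniform on precompact sets.

Let $u\in\sC$ and $\eps>0$, and apply Proposition \ref{p:blow} with $\Lambda$ large. The functions $u^T$, $T\in\bigcup_n\sG_n$, have energy one and form a precompact set $\sK$. For large $n$ the cells outside $\sG_n$ have total $\Gam(u)$-measure less than $\eps$. For any $p$-form $\sB\le C\sE$,
\begin{equation}\label{e:avg}
\sR^n\sB(u)=\sum_{T\in\sS_n}\Gam(u)(T)\,\sB(u^T).
\end{equation}
Taking $\sB=\sR^{n_j}\sA$, we get
$$\limsup_n|\sR^n\sA(u)-c\,\sE(u)|\le\sE(u)\sup_{\sK}|\sR^{n_j}\sA-c|+C\eps .$$
Let $j\to\infty$, and then $\eps\to0$. \qed

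The same use of (\ref{e:avg}) shows that, for $p$-forms $\sB_j\le C\sE$,
\begin{equation}\label{e:usc}
\limsup_j\sB_j\le c\,\sE\ \hbox{ on }\sC\quad\Longrightarrow\quad\limsup_jc(\sB_j)\le c .
\end{equation}

\medskip\noindent{\bf Proof of Corollary \ref{c:net}.} Let $\sN_n(f)$ be $\rho^n$ times the network energy of $f:\sS_n\to\bR$. By the third condition on $\sD$, $\sN_n$ is comparable to $\rho^nV_n$. By (E4), a pair of neighbors $T,T'$ contributes at most $C\Gam(u)(T(A_0))$ to $\sN_n(\bar u_n)$. We regard $f$ as a step function on $F$. We use $\Gamma$-convergence \cite{DM} with respect to the uniform norm.

\smallskip\noindent Step 1: boundary values. Let $u\in\sC$, and let $f_n\to u$ uniformly. Let $\eta\in\sC_c(F^o)$ take values in $[0,1]$, and equal $1$ at distance more than $\delta$ from the boundary of the cube. Put $g_n=\bar\eta_nf_n+(1-\bar\eta_n)\bar u_n$. Let $Y_\delta$ be the $2\delta$-neighborhood of that boundary. Then
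$$\sN_n(g_n)^{1/p}\le\sN_n(f_n)^{1/p}+C\,\Gam(u)(Y_\delta)^{1/p}+C\|f_n-\bar u_n\|_\infty\,\sE(\eta)^{1/p}$$
for large $n$. Let $\delta\to0$ slowly. By Lemma \ref{l:glue}(b), at a cost $o(1)$ we can make a sequence of bounded energy equal to $\bar u_n$ on the cells which meet the boundary of the cube.

\smallskip\noindent Step 2: subsequential limits. Any sequence of levels has a subsequence $n_j$ along which $\sN_{n_j-k}$ has a $\Gamma$-limit $\sA_k$, for every $k$. On $\sC$ these limits are $p$-forms, and $C^{-1}\sE\le\sA_k\le C\sE$ by (\ref{e:comp}) and (\ref{e:In}). Restricting to the cells of $\sS_1$ gives $\sA_k\ge\sR\sA_{k+1}$. For the reverse inequality, modify recovery sequences on these cells as in Step 1, and put them together. The pairs which join different cells contribute $o(1)$, since grid planes are null. By Proposition \ref{p:uni}, $\sA_0=c\,\sE$ on $\sC$, with $c>0$.

\smallskip\noindent Step 3: $c$ does not depend on the subsequence. Define a $p$-form by
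$$\sB_m(u)=\min_f\sN_m(f)+C\,\Gam(u)(Y_{CL^{-m}}),$$
where $f$ is required to equal $\bar u_m$ on the cells which meet the boundary of the cube, and $C$ is large. By Step 1, $\limsup_j\sB_{n_j}\le c\,\sE$. Now fix $m$, and on each $T\in\sS_n$ use the minimizer for $\sB_m(u\circ\Psi_T)$. Its values lie in the range of $u$ on $T$. So we obtain functions on $\sS_{n+m}$ which converge uniformly to $u$ as $n\to\infty$, and whose energies are at most $\sR^n\sB_m(u)$. If $c'$ is the constant for another subsequence, it follows that $c'\le c(\sB_m)$ for every $m$. By (\ref{e:usc}), $c'\le c$, and by symmetry $c'=c$. So the whole sequence $\sN_n$ $\Gamma$-converges to $c\,\sE$ on $\sC$.

\smallskip\noindent Step 4: if $f_n\to u\in\sF$ in $L^p$, then $\liminf\sN_n(f_n)\ge c\,\sE(u)$. We may assume that $\sN_n(f_n)$ is bounded. Adding the cell averages of a function of small energy, we may also assume that $u\in\sC$. Put $g_n=f_n-\bar u_n$. Let $g_n^*(T)$ be the maximum of $|g_n|\wedge1$ over the cells which meet $T(A_0+2)$, and let $v_n=I_ng_n^*$. Then $v_n$ and $uv_n$ are bounded in $\sF$ and tend to $0$ in $L^p$. So they tend to $0$ weakly in $\sF$, and
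$$\int v_n\,d\Gam(u)=\Gam(u;uv_n)(F)-\int u\,d\Gam(u;v_n)\to0 .$$
Hence, for each $\delta>0$, the pairs containing a cell where $|g_n|>\delta$ contribute $o(1)$ to $\sN_n(\bar u_n)$. Replace $g_n$ by $(-\delta)\vee g_n\wedge\delta$. On those pairs the new increment of $f_n$ is a convex combination of the old one and the increment of $\bar u_n$, and on the other pairs it is unchanged. So the energy increases by at most $o(1)$. Let $\delta\to0$ slowly, and apply Step 3.

\smallskip\noindent Step 5. Take $i=1$, and let $f_n$ be the minimizer for $C_n^1$. For $u\in\sU$, truncating and rescaling a recovery sequence gives $\limsup\rho^nC_n^1\le c\,\sE(u)$. Thus $\limsup\rho^nC_n^1\le c\gamma$.

The functions $I_nf_n$ therefore form a bounded sequence in $\sF$, and they lie in $\sU$. Since $m_F\rho>1$, (E4) shows that $\sF$ embeds compactly in $L^p$, and also $\|f_n-I_nf_n\|_p\to0$. So every subsequence of $f_n$ has an $L^p$ limit point in the closure of $\sU$. By Step 4, $\liminf\rho^nC_n^1\ge c\gamma$. Since $\sE$ is invariant under permutations of the coordinates, the limit is $c\gamma$ in every direction. \qed

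\begin{remark}\label{r:open}{\rm
For the solid cube $\rho=L^{p-d}$ and $N=L^{d-1}$. Then $\rho N=L^{p-1}$, and all the results of the Introduction fail. We expect them to hold for every other GSC, but we have not proved this. Our argument needs one plane which is both a mirror (for Lemma \ref{l:flux}) and a bottleneck at all scales (for Lemma \ref{l:decay}). Monotonicity provides such a plane. When $L$ is even, or when the holes avoid the middle of the cube, the mid-plane is not a bottleneck, and a further idea is needed.}
\end{remark}

\end{document}
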